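# Breaking of small periodic two dimensional gravity water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the line, small, smooth and decaying data for the two dimensional gravity water waves equation give rise to global solutions. We prove that small data global existence fails on the circle. For any $s<13/4$ and any small $\varepsilon$, there is a smooth periodic initial state, of size $\varepsilon$ in $H^s$ and in $C^s$, whose slope becomes infinite before time $C\varepsilon^{-3}\log(1/\varepsilon)$. A normal form yields four long waves whose cubic interaction compresses the free surface exponentially in time. This compression amplifies finitely many short wave packets, which focus at one point and overturn the surface.

# Introduction

## 1. Description of the main result

Consider an incompressible and irrotational fluid of infinite depth, with gravity $g=1$ and no surface tension, lying below the graph $y=\eta(t,x)$. Let $\phi$ be the velocity potential, $\psi$ its trace on the surface and $G(\eta)$ the Dirichlet–Neumann operator. The motion is governed by the Craig–Sulem–Zakharov system

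$$
\partial_t\eta=G(\eta)\psi,\qquad \partial_t\psi+\eta+\frac12\psi_x^2-\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}=0. \tag{1}
$$

For $x\in\mathbb R$ and small localized data, Wu [W2] proved almost global existence. Global existence is due to Alazard and Delort [AD1, AD2] and to Ionescu and Pusateri [IP]; see also Ifrim and Tataru [IT]. These proofs combine a normal form with dispersive decay.

For $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$ there is no decay, and only lower bounds are known for the lifespan of general data of size $\varepsilon$. The bound $c\varepsilon^{-2}$ holds with $\eta\in H^2$ (Hunter, Ifrim and Tataru [HIT]), and even with $\eta\in H^{7/4}$ (Ai, Ifrim and Tataru [AIT]). The bound $c\varepsilon^{-3}$ was proved for very regular data by Berti, Feola and Pusateri [BFP]; see also Wu [W3] and Deng, Ionescu and Pusateri [DIP]. Some special solutions are global, such as the quasi-periodic waves of Feola and Giuliani [FG]. Whether all small solutions are global has remained open; see Berti's survey [B].

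In the opposite direction, Castro, Córdoba, Fefferman, Gancedo and López-Fernández [CCFGL] constructed graphs that turn over, but their data are not small. For nonzero constant vorticity, Langella, Maspero, Murgante and Terracina [LMMT] found small solutions whose high Sobolev norms become large. Those solutions stay small in $C^1$ on the time interval considered.

**Theorem.** *Let $2\le s<13/4$. There is $C>0$ such that, for every small $\varepsilon>0$, one can find $\eta_0,\psi_0\in C^\infty(\mathbb T)$ with*

$$
\|\eta_0\|_{C^s}+\|\psi_0\|_{C^s}+\|(\nabla\phi_0)|_{y=\eta_0}\|_{C^{s-1/2}}\le\varepsilon
$$

*for which the maximal smooth solution of (1) has a lifespan $T_*\le C\varepsilon^{-3}\log(1/\varepsilon)$, and*

$$
\|\partial_x\eta(t)\|_{L^\infty}\to+\infty\quad\text{as }t\to T_*.
$$

*The elevation and the velocity remain $O(\varepsilon)$. The surface continues past $T_*$ as a smooth embedded curve, and overturns.*

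The Hölder norms may be replaced by Sobolev norms. Thus no ball of $H^3$ centered at the rest state consists of global solutions of (1). To our knowledge this is the first breakdown result for (1) with small data. The breaking time is within a logarithm of the scale $\varepsilon^{-3}$.

Two limitations should be stated. We do not know whether the theorem holds for $s\ge13/4$. Also, what breaks down is the graph: the curve itself stays smooth on the interval we consider.

## 2. Outline of the proof

We reverse time, and construct a solution which is overturned at $t=0$ and small at $t=T$.

• **Long waves.** We superpose waves of amplitude $\varepsilon$ and wave numbers $1,2,4,8$. Because $\sqrt4=2\sqrt1$ and $\sqrt8=2\sqrt2$, surface particles undergo a non-uniform drift of size $\varepsilon^3$. For suitable amplitudes, this drift is $\dot Y=\sigma\sin Y\cos^3Y$ in a moving frame, with $\sigma\sim\varepsilon^3$. It stretches the surface exponentially near $Y=0$. Since its sinks are degenerate, it compresses the surface at most polynomially.

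The use of a resonant transport term to change frequencies is due to Maspero and Murgante [MM] and to [LMMT], where that term is quadratic in the amplitude. Here it is cubic, and related to the five-wave interactions of Dyachenko, Lvov and Zakharov [DLZ].

• **One pulse.** At the point of stretching we add a pulse of frequency $\mu$ and fixed small steepness $\delta$. It disperses, and the stretching then lowers its frequency to $\mu^{1/2}$. Its wave action [BG], of order $\mu^{-7/2}$, is conserved. Its final amplitude is therefore $\mu^{-13/8}=(\mu^{1/2})^{-13/4}$, which explains the exponent $13/4$. Read forward in time, this is the squeezing of short waves by long ones observed numerically in [IV].

We justify this picture by an expansion to all orders, in the manner of Grenier [G]. The error is controlled by a variant of the cubic linearized energy of [HIT].

• **Finitely many pulses.** Each pulse turns the tangent at the focus by about $\delta$. We repeat the construction about $4/\delta$ times, at widely separated frequencies, each solution serving as background for the next. That a wave can be steep while remaining weakly nonlinear at every scale was observed in [W3]. Constructions by successive layers have been used for the Euler equations by Córdoba and Martínez-Zoroa [CMZ].

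# Chapter 1. Statement of the main result

## 1.1. The equations in conformal variables

We work on $\mathbb T_\lambda=\mathbb R/2\pi\lambda\mathbb Z$, with $\lambda=1$ unless otherwise stated, and write $\partial=\partial_\alpha$. Let $H$ be the Hilbert transform, $|D|=H\partial$, $P=\frac12(\mathrm{Id}-iH)$ and $\bar P=\mathrm{Id}-P$. A function is *holomorphic* if its spectrum lies in $(-\infty,0]$.

Set $\mathcal B(f,g)=\frac12(f|D|g+g|D|f-|D|(fg))$. Then $\mathcal B(f,\bar f)\ge0$, and for holomorphic $f,g$,

$$
\mathcal B(f,\bar g)=if_\alpha\bar g-i\partial P(f\bar g)=-if\bar g_\alpha+i\partial\bar P(f\bar g).\tag{1.1}
$$

Indeed, all three expressions multiply $e^{-ik\alpha}e^{il\alpha}$ by $\min(k,l)$.

**Definition 1.1.** A *state* is a pair $u=(Z,Q)$ such that $W=Z-\alpha$ and $Q$ are smooth and holomorphic, $\operatorname{Re}W$ has mean zero, and $Z_\alpha$ has no zero in the closed lower half-plane. We take $Q$ modulo constants, and set

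$$
X=1/Z_\alpha,\quad R=XQ_\alpha,\quad \theta=\operatorname{Im}\log X,\quad \Gamma=\bar XR_\alpha,\quad\gamma=\operatorname{Im}\Gamma,
$$

$$
b=2\operatorname{Re}P(R\bar X),\quad A=1+\mathcal B(R,\bar R),\quad a=A|X|^2.
$$

For a curve of states, $D_t=\partial_t+b\partial$ and $m=D_t\log a-b_\alpha$. A *particle* is a trajectory of $\dot\alpha=b$.

The water waves equations are

$$
\mathcal E(u):=\Big(\operatorname{Im}(Z_t\bar Z_\alpha+Q_\alpha),\ \operatorname{Re}(Q_t-RZ_t)+\tfrac12|R|^2+\operatorname{Im}Z\Big)=0,\tag{1.2}
$$

the second one modulo functions of $t$. They are invariant under $(t,Q)\mapsto(-t,-Q)$. When $\operatorname{Re}Z_\alpha>0$ they are equivalent to (1), through $\eta(\operatorname{Re}Z)=\operatorname{Im}Z$ and $\psi(\operatorname{Re}Z)=\operatorname{Re}Q$. Every state generates a unique smooth solution, which can be continued as long as $X,Z_\alpha,R$ remain bounded in $C^2$ ([W1], [HIT, Theorem 1]).

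For exact solutions, the following identities go back to [W1, HIT].

**Lemma 1.2.** *Let $\mathcal E(u)=(f,g)$ and $q=2iZ_\alpha P(|X|^2f)$. Then*

$$
D_tZ=\bar R+q,\qquad D_tR=i-iAX+X(qR_\alpha+2\partial Pg).\tag{1.3}
$$

*If $u$ is a solution, then moreover*

$$
\operatorname{Re}\Gamma=D_t\log(a/|X|)-m,\qquad m=D_t\log A-2\operatorname{Im}\mathcal B(R,\bar X),\tag{1.4}
$$

$$
D_t\theta=\gamma,\qquad D_t\gamma+a|D|\theta=-\operatorname{Im}\Gamma^2-|X|^2A_\alpha.\tag{1.5}
$$

*Proof.* The function $XZ_t$ is holomorphic, has imaginary mean, and has imaginary part $|X|^2f-\operatorname{Im}(R\bar X)$. Hence $XZ_t=\bar RX-b+Xq$. Likewise $Q_t-RZ_t-iW=2Pg-P|R|^2$ up to a constant. Differentiating this identity and using (1.1) gives (1.3).

For a solution, $D_t\log\bar Z_\alpha=\Gamma-b_\alpha$, and (1.1) gives $2\operatorname{Re}\Gamma-b_\alpha=2\operatorname{Im}\mathcal B(R,\bar X)$. This proves (1.4) and the first equation of (1.5). The second is the imaginary part of $D_t\Gamma=-\Gamma^2-i\bar X\partial(AX)$, since $\partial\log|X|=|D|\theta$. ∎

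We write a second state as $u'=(Z+w,\ Q+Rw+r)$ and denote its coefficients by primes. We describe it by the real pair

$$
v=(n,\varphi)=(\operatorname{Im}(w\bar Z_\alpha),\operatorname{Re}r),\qquad\text{so that}\quad w=2iZ_\alpha P(|X|^2n),\quad r=2P\varphi.
$$

By the definition of $R$ and by (1.3),

$$
\rho:=R'-R=X'(r_\alpha+R_\alpha w),\qquad b'-b=X'(\bar\rho-D_tw+q'-q).\tag{1.6}
$$

**Lemma 1.3.** *If $u$ is a solution, then $\mathcal E(u')=\mathcal Lv+\mathcal N$, where*

$$
\mathcal Lv=\big((D_t+b_\alpha)n-|D|\varphi,\ D_t\varphi+an\big),\qquad
\mathcal N=\big(\operatorname{Im}(\bar w_\alpha D_tw),\ \tfrac12|\rho|^2-\operatorname{Re}(\rho D_tw)\big).
$$

*For general $u$ one must add $\mathcal E(u)$, and products of $w$ or $w_\alpha$ with the error terms of (1.3) or their derivatives.*

*Proof.* In both $\mathcal E(u)$ and $\mathcal E(u')$ one may replace $\partial_t$ by $D_t$. Expanding with (1.3) gives

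$$
\operatorname{Im}\big((\bar Z_\alpha+\bar w_\alpha)D_tw+R_\alpha w+r_\alpha\big),\qquad \operatorname{Re}(D_tr-iAXw-\rho D_tw)+\tfrac12|\rho|^2.
$$

We conclude with $(D_t+b_\alpha)\bar Z_\alpha=R_\alpha$ and $\operatorname{Im}r_\alpha=-|D|\varphi$. ∎

## 1.2. Main theorem

**Theorem 1.4.** *Let $2\le s<13/4$. There is $C>0$ such that, for every small $\varepsilon$, equation (1.2) has a smooth solution on $[0,T]\times\mathbb T$, with $T\le C\varepsilon^{-3}\log(1/\varepsilon)$, satisfying:*

*i) $\|W(0)\|_{C^s}+\|Q(0)\|_{C^s}+\|R(0)\|_{C^{s-1/2}}\le C\varepsilon$;*

*ii) $|W|+|R|\le C\varepsilon$ on $[0,T]\times\mathbb T$;*

*iii) $\operatorname{Re}Z_\alpha(T,\cdot)$ takes negative values.*

After replacing $\varepsilon$ by a fixed multiple, this implies the theorem of the introduction. Indeed, let $T_*$ be the first time at which $\operatorname{Re}Z_\alpha=|X|^{-1}\cos\theta$ vanishes. Before $T_*$ we have a smooth solution of (1), and its maximal slope $\max|\tan\theta|$ tends to infinity. The curve is embedded as long as $\operatorname{Re}Z_\alpha\ge0$, and hence for some time afterwards.

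# Chapter 2. Stability of approximate solutions

All constants in this chapter are independent of $\lambda\ge1$. We use the Hilbert norms

$$
|v|_s^2=\|n\|_{H^s}^2+\|\varphi\|_{H^{s+1/2}}^2,\qquad \|v\|_s^2=\|n\|_{H^s}^2+\||D|^{1/2}\varphi\|_{H^s}^2,
$$

and the density $\mathcal D(v)=(|D|^{1/2}\varphi)^2+an^2$.

## 2.1. A weighted energy identity

**Lemma 2.1.** *Let $h,c,c_1,c_2$ be real functions, and suppose that*

$$
(D_t+b_\alpha+c_1)n=|D|\varphi,\qquad (D_t+c_2)\varphi=-an.\tag{2.1}
$$

*Then $E_{h,c}=\int \big(h(\varphi|D|\varphi+an^2)+cn\varphi\big)$ satisfies*

$$
\begin{aligned}
\dot E_{h,c}=\int\Big[&(D_th+c-2c_2h)\,\varphi|D|\varphi+(D_th+(m-2c_1)h-c)\,an^2\\
&-(an+c_2\varphi)[|D|,h]\varphi+(D_tc-(c_1+c_2)c)\,n\varphi-(h\varphi)_\alpha[b,H]\varphi_\alpha\Big].
\end{aligned}\tag{2.2}
$$

*If $c=h(m/2-c_1+c_2)$, then modulo $O(|v|_0|v|_{-1/2})$,*

$$
E_{h,c}\equiv\int h\mathcal D(v),\qquad \dot E_{h,c}\equiv\int\Big(D_th+\big(\tfrac m2-c_1-c_2\big)h\Big)\mathcal D(v).\tag{2.3}
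$$

*The constants are polynomial in finitely many norms of $a,b_\alpha,m,h,c,c_1,c_2$ and their $D_t^j\partial^l$ derivatives.*

*Proof.* For (2.2), use $\frac d{dt}\int F=\int(D_t+b_\alpha)F$ and

$$
(D_t+b_\alpha)|D|\varphi=|D|D_t\varphi+\partial[b,H]\varphi_\alpha .
$$

Then (2.3) follows from the commutator bounds (A.1) of the appendix. ∎

## 2.2. Polynomial stability

**Definition 2.2.** A curve of states on a time interval $I$ is *controlled by* $\Lambda\ge2$ if $|I|\le\Lambda^C$ and the following hold.

i) The functions $X,Z_\alpha,A,R_\alpha,b_\alpha$ and their $D_t^j\partial^l$ derivatives are bounded by $\Lambda^{C}$, with $C=C(j,l)$.

ii) There is $h>0$ such that $h^{\pm1}$ obey the same bounds and $D_t\log h+m/2\le\varrho(t)$, where $\varrho\ge0$ and $\int_I\varrho\le C\log\Lambda$.

iii) Solutions of $\mathcal Lv=0$ satisfy $\|v(t)\|_0\le\Lambda^C\|v(t')\|_0$ for $t'\le t$.

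Set $s_0=21/2$ and

$$
d_s(u,u')=\|w\|_{H^s}+\||D|^{1/2}r\|_{L^2}+\|\rho\|_{H^{s-1/2}}.
$$

**Proposition 2.3.** *Let $u$ be controlled by $\Lambda$ on $I=[t_-,t_+]$. There are constants $C_s$, depending only on $s$ and on the exponents in Definition 2.2, with the following properties.*

*i) For $s\in\mathbb N$, solutions of $\mathcal Lv=0$ satisfy $\|v(t)\|_s\le\Lambda^{C_s}\|v(t')\|_s$ for $t'\le t$.*

*ii) Let $s\in s_0+\mathbb N$, let $u'$ be a solution defined near $t_-$, and set*

$$
\epsilon_s=d_s(t_-)+\sup_I\|\mathcal E(u)\|_{H^{s+2}}.
$$

*If $\epsilon_s\le\Lambda^{-2C_s}$, then $u'$ exists on $I$ and $d_s\le\Lambda^{C_s}\epsilon_s$.*

*iii) If $u,u'$ are solutions on $I$ with $|Xw_\alpha|\le1/2$ and $d_{s_0}\le\Lambda$, then $d_s\le\exp(\Lambda^{C_s})(1+d_s(t_-))$ for $s\in s_0+\mathbb N$.*

*Proof.* In this proof $\lesssim$ allows a factor $\Lambda^C$.

*Step 1: the linear equation.* The pair $\partial^sv$ solves (2.1) with $c_1=c_2=sb_\alpha$, up to a source of $|\cdot|_0$-norm $\lesssim\|v\|_{s-1/2}$. We use (2.3) with the weight $h_s=a^{2s}h^{4s+1}$. Since $b_\alpha=D_t\log a-m$, the coefficient of $\mathcal D$ in $\dot E$ is

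$$
(4s+1)(D_t\log h+m/2)h_s\le C\varrho h_s .
$$

All other terms are $\lesssim\|v\|_s\|v\|_{s-1/2}$. By interpolation they are at most $\Lambda^{-C'}\|v\|_s^2+\Lambda^{C''}\|v\|_0^2$, with $C'$ as large as we wish. Gronwall's lemma and Definition 2.2 iii) give i).

*Step 2: differences of coefficients.* Assume that $|Xw_\alpha|\le1/2$ and $d_{s_0}\le\Lambda$. We have

$$
b'-b=2\operatorname{Re}\big(P(\rho\bar X')+[P,R](\bar X'-\bar X)\big).
$$

By (A.3), $X'-X=-XX'w_\alpha$ is the derivative of a function of $L^2$-norm $\lesssim\|w\|_{L^2}$. By (1.1),

$$
A'-A=2\operatorname{Im}(\rho\bar R_\alpha)-2\operatorname{Im}\partial[\bar P,\bar R]\rho+\mathcal B(\rho,\bar\rho).\tag{2.4}
$$

So (A.1) and the usual product estimates give

$$
\|X'-X\|_{H^{s-1}}+\|b'-b\|_{H^{s-1/2}}+\|A'-A\|_{H^{s-1/2}}\lesssim d_s .
$$

Applying $D_t$ to (2.4) and to $X'-X$, and using (1.3), we also get $\|m'-m\|_{C^1}\lesssim d_{s_0}+\epsilon_{s_0}$. No bound on the undifferentiated $R$ or $b$ is used.

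Next, $\log(X'/X)=2iP(\theta'-\theta)$, and

$$
\gamma'-\gamma=|X'|^2\operatorname{Im}(Z'_\alpha\rho_\alpha)+\operatorname{Im}((\bar X'-\bar X)R_\alpha),
$$

where $Z_\alpha'\rho_\alpha$ is holomorphic with mean zero. Hence $d_s$ is equivalent, up to factors $\Lambda^C$, to

$$
\|v\|_0+\|\theta'-\theta\|_{H^{s-1}}+\|\gamma'-\gamma\|_{H^{s-3/2}}.
$$

*Step 3: the highest derivatives.* We subtract the equations (1.5) for $u'$ and $u$; for $u$ they hold up to errors $\lesssim\epsilon_s$. By (2.4), the difference of the right-hand sides of the second equation is

$$
-2\operatorname{Im}\big((\Gamma+\bar\Gamma)(\Gamma'-\Gamma)\big)=-4(\operatorname{Re}\Gamma)(\gamma'-\gamma),
$$

up to a term of $H^{s-3/2}$-norm $\lesssim F:=d_{s-1/2}+d_{s_0}d_s+\epsilon_s$.

Let $j=s-3/2$. The pair $\big(-\partial^j(\gamma'-\gamma)/a',\ \partial^j(\theta'-\theta)\big)$ then solves (2.1) for the coefficients $a',b'$, with a source $\lesssim F$ and

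$$
c_1=m'+jb'_\alpha+4\operatorname{Re}\Gamma,\qquad c_2=jb'_\alpha.
$$

We use the weight $h_j=a^{2j+4}|X|^{-4}h^{4j+7}$, and compute $c$ from the unprimed coefficients. By (1.4) and Step 2, the coefficients of the two main terms of (2.2) equal $(4j+7)(D_t\log h+m/2)h_j$, up to errors $\lesssim d_{s_0}+\epsilon_{s_0}$ in $C^1$. Arguing as in Step 1, we obtain

$$
\sup d_s\lesssim\exp\big(\Lambda^C(\epsilon_{s_0}+\sup d_{s_0})\big)\,(\epsilon_s+\sup\|v\|_0).
$$

This proves iii). By Lemma 1.3, (1.6) and Definition 2.2 iii), we also have $\sup\|v\|_0\lesssim\epsilon_s+\sup d_{s_0}^2$. A continuity argument gives ii). ∎

# Chapter 3. Normal form and long waves

We fix a function $L=L(\varepsilon)$ with $\log(1/\varepsilon)\ll L\le\log^2(1/\varepsilon)$, and set

$$
T=\varepsilon^{-3}L,\qquad \underline h(t)=(1+\varepsilon^3t)^{-3/2}.
$$

The symbols $O$, $o$ and $\ll$ refer to the limit $\varepsilon\to0$.

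## 3.1. Two normal forms

Set

$$
\tfrac1{\sqrt2}(|D|^{-1/4}\eta+i|D|^{1/4}\psi)=(2\pi)^{-1/2}\sum_{k\neq0}z_ke^{ikx},\qquad \omega_k=\sqrt{|k|}.
$$

Then (1) reads $\dot z_k=-i\partial_{\bar z_k}\mathcal H$, and the quadratic part of $\mathcal H$ is $\mathcal H_2=\sum\omega_k|z_k|^2$. We use the following result of Dyachenko–Zakharov and Craig–Worfolk ([DZ, CW], stated in [BFP, Theorem 1.4]). The formal Birkhoff normal form of $\mathcal H$ is $\mathcal H_2+\mathcal H_4+\mathcal H_5+\cdots$, with

$$
\mathcal H_4=\frac1{4\pi}\sum_k|k|^3|z_k|^4+\frac1{2\pi}\sum_{k\ne l}kl\min(|k|,|l|)\,|z_k|^2|z_l|^2 .
$$

Only the formal statement is needed. All transformations below commute with translations. They therefore send a trigonometric polynomial to a power series in $\varepsilon$ whose coefficients are trigonometric polynomials, and so do their differentials. We truncate these series.

Let $\mathbb S=\{1,2,4,8\}$. Write $z_l=\varepsilon\sqrt{I_l}e^{-i\vartheta_l}$ for $l\in\mathbb S$, and $z_k=\varepsilon\zeta_k$ for $k\notin\mathbb S$. Put

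$$
p_l=lI_l/\pi,\qquad R_l=\sqrt{\omega_lp_l},\qquad U(I)=\sum_{l\in\mathbb S}lp_l,
$$

and $p_k=0$ for $k\notin\mathbb S$. At $\zeta=0$, the term $\mathcal H_4$ shifts the frequency $\omega_k$ by $\varepsilon^2\Omega_k$, where

$$
\Omega_k=kU-k\sum_{l\in\mathbb S}(l-|k|)_+\,p_l-\tfrac12k^2p_k .
$$

We define $I^0$ by $(p_1,p_2,p_4,p_8)=(4-x_0,\ x_0,\ 1,\ 1+x_0/2)$. The number $x_0\in(0,4)$ is chosen, by the intermediate value theorem, so that

$$
\sigma_0:=8R_1^2R_4=32R_2^2R_8 .\tag{3.1}
$$

Set $\sigma=\sigma_0\varepsilon^3$ and $U_0=U(I^0)$. Define an additive map on $\mathbb Z[\sqrt2]$ by $\Delta(j+j'\sqrt2)=j(12+4x_0)+j'(16+8x_0)$. At $I=I^0$,

$$
\Omega_l=lU_0-\Delta(\omega_l)\quad(l\in\mathbb S),\qquad \Omega_k>kU_0-\Delta(\omega_k)\quad(k\notin\mathbb S,\ \omega_k\in\mathbb Z[\sqrt2]).\tag{3.2}
$$

The equalities are checked by substitution. In the inequality, $k<0$ or $k\ge9$, so that $\Omega_k\ge kU_0$.

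For $\nu\in\mathbb Z^{\mathbb S}$, write $k(\nu)=\sum\nu_ll$, $\omega(\nu)=\sum\nu_l\omega_l$ and $|\nu|=\sum|\nu_l|$. If $\omega(\nu)=0$, then $\nu_1=-2\nu_4$ and $\nu_2=-2\nu_8$. Therefore

$$
\omega(\nu)=0\ \Rightarrow\ |\nu|\in3\mathbb N,\qquad \omega(\nu)=k(\nu)=0\ \Rightarrow\ |\nu|\in9\mathbb N.\tag{3.3}
$$

**Lemma 3.1.** *Given $N$, a further formal symplectic transformation, defined for $I$ near $I^0$, reduces the rescaled Hamiltonian to*

$$
\mathcal H_2+\varepsilon^2\Big(\mathcal G(I,\vartheta)+\sum\mathcal G_{kk'}(I,\vartheta)\zeta_k\bar\zeta_{k'}+O(\zeta^3)\Big)+O(\varepsilon^N).
$$

*Here $\mathcal G=\mathcal H_4(I)+\varepsilon^2\mathcal G_2(I)+O(\varepsilon^3)$, and $(\mathcal G_{kk'})$ is Hermitian with finitely many nonzero off-diagonal entries.*

*Proof.* Order by order in $\varepsilon$, we remove the monomials $\zeta_ke^{i\nu\cdot\vartheta}$ and $\zeta_k\zeta_{k'}e^{i\nu\cdot\vartheta}$, and their conjugates. At each order $|\nu|$ is bounded, and all monomials are resonant.

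In the first case, $k=k(\nu)$ and $\omega_k=\omega(\nu)$. In the second, $k+k'=k(\nu)$ and $\omega_k+\omega_{k'}=\omega(\nu)$; by linear independence of square roots, both $\omega_k$ and $\omega_{k'}$ then belong to $\mathbb Z[\sqrt2]$. In both cases there are finitely many monomials.

Such a monomial commutes with $\mathcal H_2$. Modulo $O(\zeta^3)$, the bracket with $\mathcal H_4$ multiplies it by $\pm i$ times

$$
\Omega_k-\sum\nu_l\Omega_l\qquad\text{or}\qquad\Omega_k+\Omega_{k'}-\sum\nu_l\Omega_l .
$$

By (3.2) these divisors are positive near $I^0$, so the monomials can be removed.

The terms of $\mathcal G$ of order $\varepsilon$ and $\varepsilon^2$ come from $\mathcal H_5$, from $\mathcal H_6$, and from brackets of two quintic monomials linear in $\zeta$. Their harmonics satisfy $|\nu|\le8$, so $\nu=0$ by (3.3). For $\mathcal H_5$ this is excluded by parity.

Finally, $\mathcal G_{kk'}\neq0$ requires $k-k'=k(\nu)$ and $\omega_k-\omega_{k'}=\omega(\nu)$, with $\nu$ in a finite set. For large $|k|$ this forces $k=k'$. ∎

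We solve the truncated system with $\zeta=0$, $I(0)=I^0$ and $\vartheta(0)=(0,0,\frac\pi2,\frac\pi2)$. Since $\dot I=O(\varepsilon^5)$, we have on $[0,T]$

$$
I=I^0+O(\varepsilon^2L),\qquad \vartheta_l=\vartheta_l(0)+(\omega_l+\varepsilon^2\Omega_l(I^0))t+O(\varepsilon L^2).\tag{3.4}
$$

Undoing the transformations and passing to conformal variables gives a curve of states $u_N$, with $\mathcal E(u_N)=O(\varepsilon^N)$ in every norm.

With $e_l=e^{i(\vartheta_l-l\alpha)}$, the Taylor coefficients of $u_N$ in $\varepsilon$ are finite sums of terms $c(I)\prod e_l^{\nu_l}$. At order $\varepsilon^j$, $|\nu|$ has the parity of $j$. At order $\varepsilon^2$, $|\nu|\le4$. At first order,

$$
R=\varepsilon\sum R_le_l+O(\varepsilon^2),\qquad X=1-\varepsilon\sum\omega_lR_le_l+O(\varepsilon^2).
$$

## 3.2. The drift of the particles

**Lemma 3.2.** *There are diffeomorphisms $Y(t,\cdot)=\alpha-\varepsilon^2U_0t+O(\varepsilon)$ of the circle, with all derivatives bounded and $Y_\alpha=1+O(\varepsilon)$, such that for $u_N$*

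$$
D_tY=\sigma\sin Y\cos^3Y+O(\varepsilon^{7/2})\quad\text{in }C^1(\mathbb T).\tag{3.5}
$$

*Proof.* We look for $Y=\alpha-\varepsilon^2U_0t+\sum_{j=1}^3\varepsilon^jY_j$, and choose $Y_j$ to remove from $D_tY$ the harmonics with $\omega(\nu)\ne0$.

By (3.3), only a function of $I$ remains at order $\varepsilon^2$. The mean of $b$ contributes $-\sum\omega_lR_l^2$ to it, and that of $b\,\partial Y_1$ contributes $2\sum\omega_lR_l^2$. Their sum is $U(I)$. Thus

$$
D_tY=\varepsilon^2(U(I)-U_0)+\varepsilon^3U_3+O(\varepsilon^4),
$$

where $U_3$ contains only harmonics with $\omega(\nu)=0$. The linear part of $b$ has mean zero. So the mean of $U_3$ involves only harmonics of odd length at most $5$, and vanishes by (3.3).

To find $\partial U_3$, we differentiate:

$$
D_t\log(aY_\alpha/A^2)=\varepsilon^3\partial U_3-(2D_t\log A-m)+O(\varepsilon^4).\tag{3.6}
$$

By (1.3) and (1.4), up to $O(\varepsilon^N)$,

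$$
A(2D_t\log A-m)=2\operatorname{Im}\big(\mathcal B(AX,\bar R)-A\mathcal B(X,\bar R)\big)+bA_\alpha-2\operatorname{Re}\mathcal B(bR_\alpha,\bar R).
$$

This is $O(\varepsilon^3)$. Hence the terms of order $\varepsilon$ and $\varepsilon^2$ of the logarithm in (3.6) depend only on $I$, and the cubic term of the left-hand side has no harmonic with $\omega(\nu)=0$. So $\partial U_3$ is the part with $\omega(\nu)=0$ of

$$
2\operatorname{Im}\mathcal B(A,\bar R)+bA_\alpha-2\operatorname{Re}\mathcal B(bR_\alpha,\bar R),
$$

evaluated at $R=\sum R_le_l$, $b=R+\bar R$ and $A=1+\mathcal B(R,\bar R)$.

The only such monomials are $e_4\bar e_1^2$, $e_8\bar e_2^2$ and their conjugates. The three terms contribute respectively $-i$, $-3i$ and $2i$, times $R_1^2R_4$, to the coefficient of $e_4\bar e_1^2$. The expression contains two derivatives, so the coefficient of $e_8\bar e_2^2$ is $-8iR_2^2R_8$.

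By (3.2) and (3.4), $e_4\bar e_1^2=ie^{-2iY}$ and $e_8\bar e_2^2=ie^{-4iY}$, up to $O(\varepsilon L^2)$. With (3.1) we get

$$
\partial U_3=\tfrac{\sigma_0}2(\cos2Y+\cos4Y)+O(\varepsilon L^2).
$$

The main term is the derivative of $\sigma_0\sin Y\cos^3Y$. ∎

## 3.3. Linear stability

**Lemma 3.3.** *There is $C$ such that, for all large $N$ and small $\varepsilon$, solutions of $\mathcal Lv=0$ around $u_N$ satisfy*

$$
|v(t)|_{-1/4}\le\varepsilon^{-C}|v(t')|_{-1/4}\qquad\text{for all }t,t'\in[0,T].
$$

*Proof.* The equation is Hamiltonian for the symplectic form $\int(n\varphi'-n'\varphi)$.

*Step 1: high frequencies.* With $\langle D\rangle=\max(1,|D|)$, set

$$
z=\langle D\rangle^{-1/4}(a^{1/4}n)+i\langle D\rangle^{1/4}(a^{-1/4}\varphi).
$$

This change of unknown is symplectic, so $\dot z=\mathcal Tz+\mathcal P\bar z$, with $\mathcal T$ skew-adjoint and $\mathcal P$ equal to its transpose. By symbolic calculus, $\mathcal T+b\partial+i\sqrt a|D|^{1/2}$ and $\mathcal P$ have order $0$.

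For $j=1,2,3$ in turn, we conjugate by the exponential of $z\mapsto\varepsilon^j\mathcal X_j\bar z$ to remove the term of order $\varepsilon^j$ of $\mathcal P$. The divisors are $\omega_k+\omega_{k'}+\omega(\nu)$, with $\nu$ in a finite set, so they are elliptic of order $1/2$ at large frequencies. The removal is thus possible, up to an operator of finite rank, with $\mathcal X_j$ symmetric of order $-1/2$.

These conjugations are symplectic, and they change the equation only by operators of order $0$. For the new unknown we obtain, with $K_0$ fixed,

$$
\Big|\frac d{dt}\|z\|_{L^2}^2\Big|\le C\varepsilon^4\|z\|_{L^2}^2+C\sum_{|k|\le K_0}|\hat z(k)|^2.\tag{3.7}
$$

Up to $O(\varepsilon^2)|v|_{-1/4}$, each of these $\hat z(k)$ is the symplectic product of $v$ with a bounded trigonometric polynomial of degree at most some fixed $K_1$.

*Step 2: low frequencies.* Linearize the truncated system of Lemma 3.1 along our trajectory. The $\zeta$ component evolves unitarily, and preserves $\{|k|\le K\}$ if $K$ is large. For the other component $(I^\flat,\vartheta^\flat)$, the quantity $\varepsilon^{-3/2}|I^\flat|+|\vartheta^\flat|$ varies at a rate $O(\varepsilon^{7/2})\ll1/T$.

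We transport a basis of these solutions to the variables $(n,\varphi)$. We add the two variations given by the symmetries $\psi\mapsto\psi+c$ and $(\eta,\psi)\mapsto(\eta+c,\psi-ct)$. This gives finitely many smooth $v_i=O(\varepsilon^{-C})$ with $\mathcal Lv_i=O(\varepsilon^{N-C})$.

In Cartesian coordinates, the differential of the change of variables is $\mathrm{Id}+\varepsilon\mathcal M+O(\varepsilon^2)$, where $\mathcal M$ shifts frequencies by a bounded amount. So, if $K$ is large, every bounded trigonometric polynomial of degree $K_1$ is at each time, up to $O(\varepsilon^2)$, a combination of the $v_i$ with coefficients $O(\varepsilon^{-C})$.

The symplectic product of $v$ and $v_i$ varies by $O(\varepsilon^{N-C})\sup|v|_{-1/4}$. Thus (3.7) yields

$$
\sup|v|_{-1/4}^2\le\varepsilon^{-C}|v(t')|_{-1/4}^2+O(\varepsilon^4T+\varepsilon^{N-C})\sup|v|_{-1/4}^2 ,
$$

and the last term is absorbed. ∎

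We now define

$$
h=(aY_\alpha)^{-1/2}\big(\cos^2Y+(1+\varepsilon^3t)^{-2}\big)^{3/4},\qquad c=mh/2,
$$

so that $\underline h\lesssim h\lesssim1$. By (3.5),

$$
m=D_t\log(aY_\alpha)-\sigma(\cos^4Y-3\sin^2Y\cos^2Y)+O(\varepsilon^{7/2}).\tag{3.8}
$$

Combining (3.5) and (3.8) gives

$$
D_t\log h+\tfrac m2\le\tfrac32\sigma(1+\varepsilon^3t)^{-2}+O(\varepsilon^{7/2}L).\tag{3.9}
$$

The right-hand side has integral $O(1)$ on $[0,T]$. This is where the degeneracy of the sinks is used.

**Lemma 3.4.** *There are quadratic forms $\mathcal K(t)$, with $0\le\mathcal K(v)\le\varepsilon^{-C}|v|_{-1}^2$, such that $E^0=E_{h,c}+\mathcal K$ satisfies*

$$
E^0\asymp\int h\mathcal D(v)+\mathcal K(v)\gtrsim\underline h\,|v|_0^2.\tag{3.10}
$$

*Along solutions of $\mathcal Lv=0$ one has $\dot E^0\le\varrho E^0$, with $\int_0^T\varrho=O(1)$.*

*Proof.* Let $\mathsf S(t,t')$ be the propagator, and let $\chi\in C_0^\infty(\mathbb R)$ equal $1$ near $0$. Set

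$$
\mathcal K(v)=\varepsilon^{-C_1}\big|\mathsf S(0,t)\chi(\varepsilon^{C_2}D)v\big|_{-1/4}^2 .
$$

The commutator of $\chi(\varepsilon^{C_2}D)$ with $\mathcal L$ has norm $O(\varepsilon^{C_2/4})$ from $|\cdot|_0$ to $|\cdot|_{-1/4}$. So Lemma 3.3 gives

$$
|\dot{\mathcal K}|\le\varepsilon^{C_2/4-C_1-C}|v|_0^2,\qquad |v|_{-1/4}^2\le\varepsilon^{C_1-C}\mathcal K+C\varepsilon^{C_2/2}|v|_0^2 .
$$

We choose $C_1$ large, then $C_2$ large. Then $\dot{\mathcal K}$ and the errors in (2.3) are at most $\varepsilon^4(\int h\mathcal D+\mathcal K)$, and (3.9) concludes the proof. ∎

Thus $u_N$ is controlled by $1/\varepsilon$, with exponents independent of $N$. By Proposition 2.3, the solution with the same initial state exists on $[0,T]$. It is $O(\varepsilon^{N/2})$-close to $u_N$ in $C^{j(N)}$, where $j(N)\to\infty$. So (3.5), (3.8), (3.9) and Lemmas 3.3 and 3.4 hold for this solution too, with the same $Y$ and the same proofs.

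For $\varepsilon\le\varepsilon(N)$, the constants in these statements can be taken independent of $N$. We let $N$ tend to infinity slowly enough as $\varepsilon\to0$. This gives a solution $u^0$ with all these properties, and with $(W^0,Q^0)=O(\varepsilon)$ in every $C^j$. From now on, $Y,h,c,\mathcal K$ are those of $u^0$.

## 3.4. Admissible solutions

For any curve of states, let $E[a]=E_{h,c}+\mathcal K$ be formed with its own coefficient $a$. As long as $a\asymp1$, these forms satisfy (3.10) and are comparable to each other.

**Definition 3.5.** A family of solutions $u$ on $[0,T]$, indexed by small $\varepsilon$, is *admissible at scale* $M=M(\varepsilon)\ge1/\varepsilon$ if the following hold.

i) $|\log|X||\le12$ and $A\le12$. Each space-time derivative of $X$ and $R$ is $O(M^C)$.

ii) $\|b-b^0\|_{L^\infty}=O(\varepsilon^4)$ and $\int_0^T\|m-m^0\|_{L^\infty}\,dt=O(1)$.

iii) There are quadratic forms $\mathcal C(t)$ with

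$$
|\mathcal C(v)|\le o(1)\,\underline h\,|v|_0^2,\qquad |\mathcal C(v)|\le M^C|v|_{-1}^2,
$$

such that $E=E[a]+\mathcal C$ satisfies $\dot E\le\varrho E$ along solutions of $\mathcal Lv=0$, where $\varrho\geq0$ and $\int_0^T\varrho=O(\log M)$.

The solution $u^0$ is admissible at scale $1/\varepsilon$. For an admissible solution, (3.5) holds in $L^\infty$, while (3.8) (with $a^0$ in the logarithm) and (3.9) hold up to errors bounded in $L^1_tL^\infty_\alpha$. In particular it is controlled by $M$.

We denote by $\alpha_*(t)$ the particle with $Y(T,\alpha_*(T))=0$. We label particles by their initial position $\beta$ relative to $\alpha_*(0)$, and set $J=\partial\alpha/\partial\beta$. Then $D_t\log(a/J)=m$.

**Lemma 3.6.** *For an admissible solution there is $c_0>0$ such that, for $|\beta|\le c_0$,*

$$
L^{-3}\min(e^{\sigma t},|\beta|^{-1})\lesssim J\lesssim\min(e^{\sigma t},|\beta|^{-1}).
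$$

*Moreover $J\asymp e^{\sigma t}$ when $e^{\sigma t}|\beta|\le c_0$.*

*Proof.* By (3.8), along each particle,

$$
J\asymp\exp\int_0^t\sigma(\cos^4Y-3\sin^2Y\cos^2Y)\,dt'.
$$

Solving (3.5) backward from $T$ shows that $Y=O(\varepsilon^{1/2})$ along $\alpha_*$.

Let $d(t)$ be the distance, in the variable $Y$, between the particles $\beta$ and $0$. While $d$ is below a small constant, $\dot d\ge\sigma d/2-O(\varepsilon^{7/2})$, so $\int\sigma d\,dt=O(1)$. Hence $J\asymp e^{\sigma t}$ for all the particles in between, and $d\asymp e^{\sigma t}|\beta|$.

Once $d$ has reached that constant, we use

$$
D_t|\sin Y|\ge\sigma|\sin Y|\cos^4Y-O(\varepsilon^{7/2}).
$$

It shows that $\int\sigma\cos^4Y\,dt=O(1)$ over the remaining time, which gives the upper bound. The lower bound holds because, by (3.9), $h^2a/J$ increases at most by a constant factor. ∎

# Chapter 4. Construction of the short waves

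## 4.1. Notations

Let $u$ be admissible at scale $M$, and let $\log M\ll\log\mu\ll L$. We replace $(Z,Q)$ by $(\mu Z,\mu^{3/2}Q)(t/\sqrt\mu,\alpha/\mu)$ and keep the same letters. The solution now lives on $[0,T']\times\mathbb T_\mu$, with $T'=\sqrt\mu\,T$. Set

$$
t_1=\sqrt\mu\,\exp\big(-\sqrt{\log M\log\mu}\big).
$$

Both $t_1$ and $T'$ equal $\mu^{1/2+o(1)}$. For fixed $j,l$ and small $\varepsilon$,

$$
|D_t^j\partial^l(X,Z_\alpha,A)|\le t_1^{-j-2l}\quad(j+l\ge1),\qquad |D_t^j\partial^l(R_\alpha,b_\alpha,m)|\le t_1^{-1-j-2l}.\tag{4.1}
$$

For $1\le t\le T'$, we write $F\preceq G$ if, for each $\epsilon'>0$, one has $F\le C_{\epsilon'}t^{\epsilon'}G$ for all small $\varepsilon$. The constants may depend on the indices involved. They depend neither on $u$ and $\mu$, nor on the parameter $\delta\in(0,1]$ introduced below; only the threshold for $\varepsilon$ does. For $t\ge t_1/2$, any factor $\mu^{o(1)}$ is absorbed by this notation.

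Define $\tau$ by $D_t\tau=\sqrt{a/J}$ and $\tau|_{t=0}=0$. For $0<\beta\le\mu^{2/3}$, set

$$
\xi=\frac\tau{2\beta},\qquad\Phi=\frac{\tau^2}{4\beta},\qquad \omega=\xi\sqrt{a/J},\qquad k=\omega^2/a .
$$

Then $D_t\Phi=\omega$ and $\Phi_\alpha=-k+\xi\tau_\alpha$. We also set

$$
\kappa=\min(e^{\sigma t/\sqrt\mu},\sqrt\mu),\qquad \ell=t\kappa,\qquad\varpi=t^{-1/2}\,\underline h(t/\sqrt\mu).
$$

Notice that $1\le\kappa\preceq t$ and $t^{-1/2}\preceq\varpi$.

Lemma 3.6 gives $\tau\asymp\min(t,\sqrt\mu/\sigma)$. In the region $\Omega=\{t\ge1,\ 1/2\le\xi\le3\}$, it then gives

$$
\kappa\preceq J\preceq\kappa,\qquad J\gtrsim1,\qquad\tau^{-1/2}J^{-1}\lesssim\varpi.\tag{4.2}
$$

For the last two bounds, note that $J\asymp\kappa$ if $\kappa\le\mu^{1/4}$, and $J\ge\mu^{1/5}$ otherwise. For $t\le t_1$ we have $J=1+o(1)$, so the constants there are independent of $u$.

We use three classes of functions:

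- $S^p$ consists of functions on $\Omega$ with $|D_t^j\partial^lf|\preceq t^{-p-j}\ell^{-l}$ for all $j,l$.
- $\mathcal O^p$ consists of finite sums $\sum_{j\ne0}f_je^{ij\Phi}$, with $f_j\in S^p$ supported in $1\le\xi\le2$.
- $\Sigma^p$ consists of functions on $[1,T']\times\mathbb T_\mu$ with $\|D_t^j\partial^lf\|_{L^2}\preceq t^{1/2-p-j}\ell^{-l}$ for all $j,l$.

By Sobolev's inequality, elements of $\Sigma^p$ satisfy the bounds of $S^p$ on the whole circle. Elements of $\omega S^p$ supported in $1\le\xi\le2$ belong to $\Sigma^p$. Elements of $\bigcap_p\Sigma^p$ are called negligible, and are omitted from the formulas.

The flow from time $t$ back to time $t'\le t$ has derivative $J(t')/J(t)=\exp(-\int_{t'}^tb_\alpha)$. By (4.1) and induction, its $l$-th derivative is $\preceq t^{2-2l}\kappa(t')/\kappa(t)$ in $\Omega$. Differentiating the integrals that define $\log J$ and $\tau$, we get

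$$
\partial\log J\in S^2,\qquad\tau_\alpha\in\omega S^1,\qquad\omega^{\pm1}\in\kappa^{\mp1/2}S^0.\tag{4.3}
$$

It follows that $(t,\xi)$ are coordinates on $\Omega$. In these coordinates, $S^p$ is described by $|(t\partial_t)^j\partial_\xi^lf|\preceq t^{-p}$. We shall often use $t^{-1/2}\preceq\omega\preceq1$.

Since $t\preceq k\ell$, non-stationary phase shows that $P(f_je^{ij\Phi})$ equals $f_je^{ij\Phi}$ if $j>0$, and vanishes if $j<0$, up to negligible terms.

For $f\in\{b,R,X,a\}$, the operators $[f,H]\partial$ and $\partial[f,H]$ are smoothing with norms $O(M^C)$ in the original variables, and so are their iterated commutators with $D_t$. In the present variables they therefore map $\Sigma^p$ to $\Sigma^{p+1}$, and $\mathcal O^p$ to negligible functions. In particular $H$ preserves $\Sigma^p$.

## 4.2. The mean flow

**Lemma 4.1.** *Let $p\ge1$ and $(f,g)\in\Sigma^{p+1}\times\Sigma^p$. Then $\mathcal Lv=(f,g)$ has a solution with*

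$$
n\in\Sigma^p,\qquad \varphi_\alpha\in\Sigma^{p+1},\qquad \||D|^{1/2}\varphi\|_{L^2}\preceq t^{1/2-p}.
$$

*Proof.* Subtracting $g/a$ from $n$, we may assume that $g=0$. The equations then give

$$
|D|\varphi=(D_t+b_\alpha)n-f,\qquad\partial(an)=-(D_t+b_\alpha)\varphi_\alpha .
$$

So one space derivative costs two time derivatives, and $t^{-2}\preceq\ell^{-1}$. By induction on $l$, the first two conclusions follow from

$$
\|D_t^jn\|_{L^2}\preceq t^{1/2-p-j}\qquad(j\ge0).\tag{4.4}
$$

A cut-off in time reduces the proof to two cases.

*Case 1: $f=0$ for $t\ge t_1$.* We take the solution which vanishes for $t\ge t_1$. It satisfies $an=-D_t\varphi$ and $(D_t^2-mD_t+a|D|)\varphi=-af$.

The operator $K=m-a\partial[b,H]Ha^{-1}$ satisfies $(D_t-K)a|D|=a|D|D_t$. Its $j$-th commutator with $D_t$ has norm $O(t_1^{-1-j})$ on $L^2$. We apply $(D_t-K)^j$ to the equation and use (2.2) with $h=1$ and $c=0$. The resulting energy norm $N_j\asymp\|D_t^{j+1}\varphi\|_{L^2}+\||D|^{1/2}D_t^j\varphi\|_{L^2}$ satisfies

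$$
|\dot N_j|\le C\sum_{i\le j}t_1^{i-j}\big(t_1^{-1}N_i+\|D_t^if\|_{L^2}\big).
$$

Integrating backward from $t_1$, we get $N_j\preceq t^{1/2-p-j}$ by induction. This proves (4.4) and the third conclusion.

*Case 2: $f=0$ for $t\le t_1/2$.* We take the solution which vanishes for $t\le t_1/2$, and return to the original variables, where losses $\mu^{o(1)}$ are allowed.

Subtract from $v$ the pair given by $\varphi^1=-\langle D\rangle^{-1}f$ and $n^1=-D_t\varphi^1/a$. The second component of the source is still zero. The first becomes the mean of $f$ minus $(D_t+b_\alpha)n^1$, and it has gained one space derivative, together with all its $D_t$ derivatives.

After $j$ such steps we apply Proposition 2.3 i) with $s=j$, and recover $j$ time derivatives from the equation. This proves (4.4). The third conclusion follows from Poincaré's inequality, because $\mu\preceq t^2$ in this case. ∎

## 4.3. The expansion

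Fix $\chi_0\in C_0^\infty((1,2))$ with $\chi_0\ge0$ and $\int\chi_0=1$. Let $a_*$ and $X_*$ be the values of $a$ and $X$ at $(0,\alpha_*(0))$. Our model is the linear wave

$$
\varphi^{\rm lin}=\delta\frac{\sqrt{a_*}}{|X_*|^2}\operatorname{Re}\int\chi_0(\xi)\xi^{-3}e^{i(\xi\sqrt{a_*}\,t-\xi^2x)}d\xi,\qquad n^{\rm lin}=-a_*^{-1}\partial_t\varphi^{\rm lin},\tag{4.5}
$$

periodized in $x$ and evaluated at $x=\alpha-\alpha_*(t)$.

We say that a real pair $v$ is an *oscillating term of order $p$* if $n\in\omega^{3/2}\mathcal O^p$ and $\varphi\in\omega^{1/2}\mathcal O^p$. It is a *slow term of order $p$* if it satisfies the conclusions of Lemma 4.1 with $p+1/2$ in place of $p$.

**Proposition 4.2.** *There is a series $v^{\rm lead}+\sum_iv_i$ of such terms, each with bounds proportional to $\delta$, with the following properties.*

*i) The leading term has order $1/2$. It is given by $n=-D_t\varphi/a$ and*

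$$
\varphi=\operatorname{Re}\big(\tau^{-1/2}(a/J)^{1/4}Ve^{i\Phi}\big),\qquad |V|\le C\delta.\tag{4.6}
$$

*The other oscillating terms have order at least $1$, and the slow terms order at least $1/2$. The orders tend to infinity.*

*ii) For each $N$, some partial sum defines for $t\ge t^{(N)}$ a curve of states $u^N$ with $\|\mathcal E(u^N)\|_{H^N}\le\delta t^{-N}$. Here $t^{(N)}$ depends only on $N$.*

*iii) For fixed $t$ and $s$,*

$$
\|v^{\rm lead}(t)-v^{\rm lin}(t)\|_s\le C_s\delta t^{-1/2}+C_s(t)\delta^2+o(1).
$$

*Proof.* We use Lemma 1.3, and expand $X'=X\sum_j(-Xw_\alpha)^j$ in (1.6). Then $\mathcal N$ is a sum of products of at least two factors among $w_\alpha$, $D_tw$, $r_\alpha+R_\alpha w$ and their conjugates, with coefficients in $S^0$.

For an oscillating term of order $p$, these three factors lie in $\omega^{5/2}\mathcal O^p$ and have only positive harmonics. For a slow term of order $p$, they lie in $\Sigma^{p+3/2}$. Moreover

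$$
2\operatorname{Im}(\bar w_\alpha D_tw)=(D_t+b_\alpha)\operatorname{Im}(w\bar w_\alpha)-\partial\operatorname{Im}(w\overline{D_tw}).
$$

So two oscillating terms of orders $p$ and $p'$ produce a zeroth harmonic in $\Sigma^{p+p'+1}\times\Sigma^{p+p'}$.

We write the residual as $(f_0,g_0)+\operatorname{Re}\sum_{j\ge1}(f_j,g_j)e^{ij\Phi}$. The *principal part* of an expression is obtained by replacing $D_t$ by $\omega\partial_\Phi$ and $\partial$ by $-k\partial_\Phi$, and dropping $b_\alpha$ and $R_\alpha$. The remainder is smaller by a factor $t^{-1/2}$.

*Step 1: the transport equation.* Let $\varphi=\operatorname{Re}(r_1e^{i\Phi})$ with $r_1\in\omega^{1/2}S^p$, and $n=-D_t\varphi/a$. Since $D_t\log\omega=D_t\log\tau+m/2$, the amplitudes of $\mathcal Lv$ are $g_1=0$ and

$$
f_1=-\frac{2i\omega}a\Big(D_t+\frac a{2\omega}\partial+\frac12D_t\log\tau-\frac m4-i\nu_1\Big)r_1-\frac1a(D_t^2-mD_t)r_1,
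$$

where $\nu_1=-a\xi\tau_\alpha/(2\omega)\in S^1$ is real. A direct computation gives

$$
\Big(D_t+\frac a{2\omega}\partial\Big)\log\xi=\frac{a\tau_\alpha}{2\omega\tau}\in S^2 .
$$

Write $r_1=\tau^{-1/2}(a/J)^{1/4}V$, and denote by a dot the time derivative at fixed $\xi$. By (4.3),

$$
f_1=-\frac{2i\omega}a\tau^{-1/2}(a/J)^{1/4}(\dot V-i\nu_1V)\quad\text{modulo }\omega^{3/2}S^{p+3/2}.\tag{4.7}
$$

*Step 2: the leading term.* Suppose that $\mathsf w=Xw$ has only positive harmonics and that $|X|^2r=(\omega/k)\mathsf w$. The principal part of $\mathcal Lv+\mathcal N$ is then

$$
\Big(0,\ A\operatorname{Im}\mathsf w+\frac A{2k}\big(|1-k\partial_\Phi\mathsf w|^{-2}-1\big)\Big).
$$

We take the Stokes expansion $k\mathsf w=i(\mathsf se^{i\Phi}+\mathsf s^2e^{2i\Phi})$, with $\mathsf s=-ik\omega r_1/A$. Its first harmonic is the principal part of the wave of Step 1, and its second harmonic is an additional term of order $1$. The second component becomes

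$$
\frac Ak\Big(\tfrac12|\mathsf s|^2+\operatorname{Re}(|\mathsf s|^2\mathsf se^{i\Phi})\Big)+\text{a cubic third harmonic}+\text{quartic terms}.
$$

We cancel the first harmonic $g_1$ by adding $-\operatorname{Re}(g_1e^{i\Phi})/a$ to $n$. To principal order this adds $-i\omega g_1/a=-k|\mathsf s|^2r_1$ to $f_1$. In view of (4.7), we must solve

$$
\dot V=i(\nu_1+\nu_2|V|^2)V,\tag{4.8}
$$

where the real function $\nu_2\in S^1$ is defined by $\nu_2|V|^2=\frac12\omega|\mathsf s|^2$. We take $V=V_0(\xi)e^{i\Psi}$, with

$$
V_0=\delta\sqrt{2\pi}\,a_*^{1/4}|X_*|^{-2}\xi^{-5/2}\chi_0(\xi),\qquad\Psi=-\frac\pi4+\int_1^t(\nu_1+\nu_2V_0^2)\,dt'\in S^0 .
$$

At fixed $t$ we have $\nu_1=o(1)$. So iii) follows from the stationary phase formula applied to (4.5).

The zeroth harmonic of the residual lies in $\Sigma^2\times\Sigma^1$. We remove it by Lemma 4.1, which adds a slow term of order $1/2$.

*Step 3: induction.* We have reached the case $p=1$ of the following property:

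$$
\begin{gathered}
(f_0,g_0)\in\Sigma^{p+3/2}\times\Sigma^{p+1/2},\qquad f_1,g_1\in\omega^{3/2}S^{p+1},\\
(f_j,g_j)\in\omega^{5/2}S^{p+1/2}\times\omega^{3/2}S^{p+1/2}\quad(j\ge2).
\end{gathered}
$$

We pass from $p$ to $p+1/2$ by three successive corrections.

(a) On the $j$-th harmonic, the principal part of $\mathcal L$ has determinant $(j-j^2)\omega^2$. So the harmonics $j\ge2$ are removed by an oscillating term of order $p+1/2$. The new oscillating errors have order $p+1$.

(b) We cancel $g_1$ as in Step 2, which leaves $f_1\in\omega^{3/2}S^{p+1}$. We then add the variation of the two-harmonic wave of Step 2 with respect to $V$, in a direction $V^\flat\in S^{p-1/2}$. This is a term of order $p$.

Its interaction with the leading term produces a second harmonic of order $p+1/2$, which is cancelled by construction. The first harmonic of order $p+1$ is given by the linearization of (4.8). We must therefore solve

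$$
\dot V^\flat-i\nu_1V^\flat-i\nu_2\big(2|V|^2V^\flat+V^2\overline{V^\flat}\big)=F,
$$

for a given $F\in S^{p+1/2}$. With $V^\flat=e^{i\Psi}(x_1+ix_2)$ and $F=e^{i\Psi}(F_1+iF_2)$, this reads

$$
\dot x_1=F_1,\qquad\dot x_2=2\nu_2V_0^2x_1+F_2 .
$$

Since $p>1/2$, the solution vanishing at $T'$ belongs to $S^{p-1/2}$. It is supported in $1\le\xi\le2$. The first harmonic of the residual now has order $p+3/2$, and the higher ones have order $p+1$.

(c) The zeroth harmonic is still in $\Sigma^{p+3/2}\times\Sigma^{p+1/2}$. Lemma 4.1 removes it by a slow term of order $p$. This creates oscillating errors of order $p+2$ and a zeroth harmonic in $\Sigma^{p+5/2}\times\Sigma^{p+5/2}$.

This completes the induction. The Taylor remainders in $X'$ are $O(\delta t^{-N})$ for any prescribed $N$, once $t$ is large. This proves ii). ∎

**Lemma 4.3.** *Let $u'=u^N$, with $N$ large and $t\ge t^{(N)}$.*

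*i) One has $\|m'-m\|_{L^\infty}\preceq t^{-3/2}$ and $|Xw_\alpha|+|A'-A|\preceq\delta t^{-1/2}$.*

*ii) There is $B=B_1e^{i\Phi}\in\mathcal O^{1/2}$ such that, in every $C^l$,*

$$
b'-b=B+\bar B+O(\varpi^2),\qquad B,\ D_tB,\ a'-a=O(\varpi).
$$

*For given $l$, and $t^{(N)}$ large enough, the constants do not depend on $N$. For $t\le t_1$ they do not depend on $u$.*

*iii) Outside $\Omega$, $|b'-b|\preceq\delta t^{-2}$.*

*Proof.* Both $\rho$ and $X'-X$ lie in $\omega^{5/2}\mathcal O^{1/2}+\Sigma^2$. Their leading terms are $\rho_1e^{i\Phi}$ and $X_1e^{i\Phi}$, with $X_1=-\omega\rho_1/A$.

By (1.1) and (4.1), pairing one of them with $R$ or $X$ in $\mathcal B$ gives an element of $\mathcal O^{3/2}+\Sigma^{3/2}$. Modulo this class, $A'-A=k|\rho_1|^2\in\Sigma^1$, so that $|D_t(A'-A)|+|\partial(A'-A)|\preceq t^{-3/2}$. Modulo the same class, $\mathcal B(\rho,\bar X'-\bar X)=k\rho_1\bar X_1$, which is real. Now i) follows from (1.4).

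Let $B$ be the full first harmonic of $b'-b$ in (1.6). The leading amplitudes of $B$, $D_tB$ and $a'-a$ are $O(\tau^{-1/2}J^{-5/4})$. The only terms of order $1$ in $b'-b-B-\bar B$ are quadratic in the leading term, with amplitudes $O(\tau^{-1}J^{-3})$. Since $k\lesssim1$ and $t^{-1/2}\preceq\varpi$, ii) follows from (4.2).

Outside $\Omega$ only slow terms contribute to (1.6), which gives iii). ∎

# Chapter 5. Energy estimates and end of the proof

## 5.1. The induction

The next statement is written in the original variables.

**Proposition 5.1.** *There is $\delta\in(0,1/10)$ with the following property. Let $u$ be admissible at scale $M$, with $|\log|X||\le11$ and $A\le11$, and let $\log M\ll\log\mu\ll L$. Then there is a solution $u'$, admissible at scale $\mu$, such that for small $\varepsilon$:*

*i) $|\log(X'/X)|\le2\delta$, $|A'-A|\le\delta$ and $|Z'-Z|+|R'-R|=O(\mu^{-1/2})$;*

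*ii) $\theta'(0,\alpha_*'(0))\ge\theta(0,\alpha_*(0))+\delta/2$;*

*iii) at time $T$, for $s\geq2$,*

$$
\|Z'-Z\|_{C^s}+\|Q'-Q\|_{C^s}+\|R'-R\|_{C^{s-1/2}}\le\mu^{s/2-13/8+o(1)}.
$$

*Proof of Theorem 1.4.* Let $j_0=\lceil4/\delta\rceil$, and define

$$
\log\mu_j=\big(\log(1/\varepsilon)\big)^{1-j/(j_0+1)}L^{j/(j_0+1)},\qquad1\le j\le j_0 .
$$

Starting from $u^0$, we apply Proposition 5.1 with $\mu=\mu_1,\dots,\mu_{j_0}$. This is possible because $2\delta j_0<9$.

For the final solution, $\theta(0,\cdot)$ has mean zero and takes a value at least $2-o(1)>\pi/2$. So $\operatorname{Re}Z_\alpha(0,\cdot)$ takes negative values. At time $T$, since $s<13/4$, this solution differs from $u^0$ by less than any power of $\varepsilon$ in the norms of the theorem. Reversing time gives the theorem with $T=\varepsilon^{-3}L$, and with a constant in i) and ii) independent of $L$.

Finally, let $T(\varepsilon)$ be the infimum of the times for which such a solution exists. Suppose that $\varepsilon^3T(\varepsilon)/\log(1/\varepsilon)$ tends to infinity along a sequence. We could then choose $L$ such that $L/\log(1/\varepsilon)$ tends to infinity more slowly along it, a contradiction. ∎

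It remains to prove Proposition 5.1. We use the variables of Chapter 4 unless otherwise stated.

## 5.2. A cubic correction of the energy

**Lemma 5.2.** *Let $u'$ be a curve of states satisfying i) and ii) of Lemma 4.3 for $t\ge t_0$, with $t_0$ a large constant. Let $\mathcal L'$ be its linearized operator.*

*i) For $t_0\le t'\le t\le t_1$, the propagator of $\mathcal L'$ between $t'$ and $t$, in either direction, has norm at most $C(t/t')^C$ for $\|\cdot\|_0$. The constant does not depend on $u$.*

*ii) Property iii) of Definition 3.5 holds for $u'$, at scale $\mu$, on $[t_0,T']$. It holds on $[0,T']$ if moreover, on $[0,t_0]$, one has $a'\asymp1$ and $b'-b$, $m'-m$ are bounded in every $C^l$.*

*Proof.* We denote differences of coefficients by tildes, and let $\mathcal L'v=0$.

*Step 1: the correction.* Set $\zeta_1=2P\varphi_\alpha=\varphi_\alpha-i|D|\varphi$ and $\zeta_2=2P(an)$. With the unprimed $D_t$,

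$$
D_t\zeta_1=-\partial\zeta_2+e_1,\qquad D_t\zeta_2=ia\zeta_1+e_2,
$$

where

$$
\begin{aligned}
e_1&=-2P\big(b_\alpha\varphi_\alpha+\partial(\tilde b\varphi_\alpha+\tilde an)\big)+2[D_t,P]\varphi_\alpha,\\
e_2&=2P\big(man-a\partial(\tilde bn)\big)+2[D_t,P](an)+2[P,a]|D|\varphi .
\end{aligned}
$$

In each line, the first term is holomorphic and is $O(\varpi)\|v\|_0$ in $H^{-2}$. The commutators involve only $u$. They are $O(t_1^{-1})\|v\|_0$, hence $O(\varpi)\|v\|_0$, in $H^2$.

Let $\mathsf h$ be either $1$ or the weight $h$. With $F=\mathsf h\bar B/a$, set

$$
\mathcal C^\flat=\operatorname{Re}\int\Big(F\zeta_1\zeta_2+\frac i{2a}(D_tF)\zeta_2^2\Big).
$$

By (A.2), $|\mathcal C^\flat|\lesssim\varpi\|v\|_0^2$. When we differentiate, the two terms in $(D_tF)\zeta_1\zeta_2$ cancel. Using (A.2) for the errors, we get

$$
\dot{\mathcal C}^\flat=\operatorname{Re}\int\Big(iaF\zeta_1^2+\frac12\Big(F_\alpha+\frac iaD_t^2F\Big)\zeta_2^2\Big)+O(\varpi^2)\|v\|_0^2 .
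$$

Since $\omega^2=ak$, the coefficient of $\zeta_2^2$ belongs to $\mathcal O^{3/2}$. Also, $\mathsf hB$ is holomorphic up to a negligible term, so it does not contribute to an integral against $\zeta_1^2$. By Lemma 4.3 ii) and (A.2),

$$
\dot{\mathcal C}^\flat=-\operatorname{Im}\int\mathsf h\,\tilde b\,\zeta_1^2+O(\varpi^2)\|v\|_0^2 .\tag{5.1}
$$

*Step 2: proof of i).* We take $\mathsf h=1$. Since $\operatorname{Im}\zeta_1^2=-2\varphi_\alpha|D|\varphi$, identity (2.2) for $u'$ reads

$$
\dot E_{1,0}=\int m'a'n^2+\operatorname{Im}\int b'\zeta_1^2 .
$$

For $t\le t_1$, the contributions of $m'$ and of $b$ are $O(1/t)\|v\|_0^2$. That of $\tilde b$ is cancelled by (5.1). So $E_{1,0}+\mathcal C^\flat$, which is comparable to $\|v\|_0^2$, has logarithmic derivative $O(1/t)$.

*Step 3: proof of ii).* We take $\mathsf h=h$, and compare in the original variables two quantities evaluated at the same $v$. The first is the derivative of $E[a']+\mathcal C$ along $\mathcal L'$. The second is the derivative of $E[a]+\mathcal C$ along $\mathcal L$, which is at most $\varrho E$.

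We use (2.2) for $E_{h,c}$. For $\mathcal K+\mathcal C$ we use the bound $M^C|v|_{-1}^2$, together with

$$
|(\mathcal L'-\mathcal L)v|_{-1}\lesssim(\|\tilde b\|_{C^{3/5}}+\|\tilde a\|_{L^\infty})|v|_0 .
$$

The difference of the two quantities is

$$
\operatorname{Im}\int h\tilde b\,\zeta_1^2+O\Big(\|\tilde m\|_{L^\infty}+M^C\big(\|\tilde b\|_{C^{3/5}}+\|\tilde a\|_{L^\infty}\big)\Big)|v|_0^2 .
$$

By Lemma 4.3, the time integral of $\underline h^{-1}\|\tilde m\|_{L^\infty}$ is $O(1)$. That of $\|\tilde b\|_{C^{3/5}}+\|\tilde a\|_{L^\infty}$ is at most $\mu^{1/10-1/4+o(1)}$.

We define $\mathcal C'$ by adding to $\mathcal C$ the form $\mathcal C^\flat$, written in the original variables and multiplied by a cut-off which increases from $0$ to $1$ between the rescaled times $\log\mu$ and $2\log\mu$. The added form is $o(1)\underline h|v|_0^2$, and it is bounded by $\mu^C|v|_{-1}^2$ by (A.2).

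In rescaled time, the term in $\tilde b\,\zeta_1^2$ and the derivative of the added form contribute together a growth rate $O(1)$ for $t\le2\log\mu$. Afterwards, by (5.1) and (3.10), they contribute $O(\varpi^2/\underline h)=O(1/t)$. The total growth rate therefore has integral $O(\log\mu)$. ∎

## 5.3. Proof of Proposition 5.1

*Step 1: the exact solution for large $t$.* By Lemmas 4.3 and 5.2, $u^N$ is controlled by $t_1$ on $[t_1,T']$, with the weight $h$. After reversing time, it is also controlled by $t$ on $[t,\min(t^2,t_1)]$, with the weight $1$, for $t^{(N)}\le t\le t_1$. In both cases, the exponents needed for a given $s$ are independent of $N$ once $t^{(N)}$ is large. In the second case they are also independent of $u$.

We choose the partial sums so long that all omitted terms have order larger than $N+1$. We define $u'$ as the solution with $u'(t_1)=u^{N(\varepsilon)}(t_1)$. Here $N(\varepsilon)\to\infty$ so slowly that, for each fixed $N$ and small $\varepsilon$, one has $d_N(u^N,u')\le\delta t_1^{-N}$ at time $t_1$.

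Fix $s$, and take $N$ large. Proposition 2.3 ii) gives $d_s(u^N,u')\le2\delta t_1^{C_s-N}$ on $[t_1,T']$. Going backward, suppose that $d_s\le\delta t^{-N}$ at time $t^2$. The same proposition gives, on $[t,t^2]$,

$$
d_s\le2\delta t^{C_s-N}\le\delta t^{-N/2}.
$$

This can be iterated with $t=t_1^{1/2},t_1^{1/4},\dots$. After enlarging $t^{(N)}$, we find that $u'$ exists on $[t^{(N)},T']$ and that

$$
d_s(u^N,u')\le\delta t^{-N/4}\qquad\text{for }t^{(N)}\le t\le T'.\tag{5.2}
$$

The time $t^{(N)}$ is independent of $u$, $\mu$ and $\delta$. In particular, Lemma 4.3 holds for $u'$.

At time $T'$ we have $\kappa=\sqrt\mu$, because $\log\mu\ll L$. In the original variables, and up to factors $\mu^{o(1)}$, the oscillating parts of $w$ and $r$ then have amplitudes $\mu^{-13/8}$ and $\mu^{-15/8}$, and each derivative costs $\mu^{1/2}$. The slow parts are at most $\mu^{-3/2+o(1)}$ in every $C^l$. With (5.2), this proves iii).

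*Step 2: the focus.* Let $t_0$ be a large constant. By Lemma 4.3 and (5.2), statement i) holds for $t\ge t_0$. Let $v$ describe $u'$ relative to $u$. By Proposition 4.2 and (5.2),

$$
\|v(t_0)-v^{\rm lin}(t_0)\|_3\le\epsilon_*:=C\delta t_0^{-1/4}+C(t_0)\delta^2+o(1).
$$

On $[0,t_0]$, the solution $u$ is controlled by $t_0$ in both time directions. If $\delta$ is small in terms of $t_0$, Proposition 2.3 ii) extends $u'$ to $[0,t_0]$, with $d_{s_0}(u,u')\le C(t_0)\delta$.

By Lemma 1.3, $\|\mathcal Lv\|_3\le C(t_0)\delta^2$. By (4.1), $\|\mathcal Lv^{\rm lin}\|_3=o(1)$. Again by (4.1), for small $\varepsilon$ the propagator of $\mathcal L$ on $[0,t_0]$ is bounded for $\|\cdot\|_3$ by a constant independent of $t_0$. So $\|v-v^{\rm lin}\|_3=O(\epsilon_*)$ on $[0,t_0]$, after increasing $C(t_0)$.

Since $Xw=2iP(|X|^2n)$ and $X'/X=(1+Xw_\alpha)^{-1}$, it follows that

$$
\log(X'/X)=i\delta\int\chi_0(\xi)e^{i(\xi\sqrt{a_*}\,t-\xi^2(\alpha-\alpha_*(t)))}d\xi+O(\epsilon_*)\tag{5.3}
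$$

for $0\le t\le t_0$ and $|\alpha-\alpha_*(t)|\le\pi\mu$. By (2.4), we also have $|A'-A|\le C(t_0)\delta^2+o(1)$.

We fix $t_0$ large, and then $\delta$ small, so that the error in (5.3) is at most $\delta/10$ for small $\varepsilon$. These choices do not depend on $u$ or $\mu$. This proves i).

*Step 3: the new distinguished particle.* The particles $\alpha_*$ and $\alpha_*'$ coincide at time $T'$. Let $\beta(t)$ be the label of the point $\alpha_*'(t)$ for the flow of $u$. Then

$$
\dot\beta=(b'-b)/J,\qquad\beta(T')=0 .
$$

As long as $|\beta|\le1$ and $t\ge t_0$, this point lies outside $\Omega$. So $|\dot\beta|\preceq\delta t^{-2}$, by Lemmas 4.3 iii) and 3.6. On $[0,t_0]$ we have $|\dot\beta|\le C(t_0)\delta$. Hence

$$
|\alpha_*'(0)-\alpha_*(0)|\le C(t_0)\delta .
$$

Over this distance, $\theta(0,\cdot)$ varies by $o(1)$, and the integral in (5.3) at $t=0$ equals $1+O(C(t_0)\delta)$. Taking the imaginary part of (5.3), and decreasing $\delta$ if necessary, we get ii).

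*Step 4: admissibility.* For each $s$, Proposition 2.3 iii) gives $d_s(u,u')=O(1)$ on the bounded interval $[0,t^{(N)}]$ not covered by (5.2). So, in the original variables, all derivatives of $X'$ and $R'$ are $O(\mu^C)$. Together with i), this gives Definition 3.5 i).

By Lemma 4.3 and the bounds on $[0,t_0]$, we have in the original variables

$$
\|b'-b\|_{L^\infty}=O(\mu^{-1/2})=O(\varepsilon^4),\qquad\int_0^T\|m'-m\|_{L^\infty}\,dt=O(1).
$$

This gives Definition 3.5 ii). Property iii) is Lemma 5.2 ii). ∎

# Appendix. Three standard estimates

The following bounds are uniform in the length of the circle.

**(A.1)** The operators $[f,H]\partial$ and $\partial[f,H]$ map $H^{-s}$ to $H^s$ for every $s$, with norms controlled by finitely many derivatives of $f_\alpha$ in $L^\infty$. The same holds for their iterated commutators with $D_t$, in terms of the $D_t^j\partial^l$ derivatives of $f_\alpha$ and $b_\alpha$.

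Indeed, the kernels are smooth near the diagonal. Away from it, they and their derivatives are combinations, with bounded coefficients, of integrable kernels and of kernels of Calderón commutators, which are bounded on $L^2$ [CM]. In particular, $[|D|,f]$ is bounded on every $H^s$. We also use that $[|D|^{1/2},f]$ is bounded on $L^2$, with norm $O(\|f\|_{C^1})$.

**(A.2)** If $f_1,f_2$ are holomorphic and $s\ge0$, then

$$
\Big|\int Ff_1f_2\Big|\le C\|F\|_{C^{2s+1}}\|f_1\|_{H^{-s}}\|f_2\|_{H^{-s}} .
$$

This follows from a dyadic decomposition, because the frequency of $F$ must be at least as large as those of $f_1$ and $f_2$.

**(A.3)** If $F$ and $w$ are holomorphic, then $Fw_\alpha=G_\alpha$ for some holomorphic $G$ with $\|G\|_{L^2}\le\|F\|_{L^\infty}\|w\|_{L^2}$. This follows from the maximum principle and the identity

$$
\|G\|_{L^2}^2=4\iint_{y<0}|y|\,|G'(\alpha+iy)|^2\,d\alpha\,dy,
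$$

valid for holomorphic $G$ of mean zero.

# Bibliography

[AD1] T. Alazard, J.-M. Delort, *Sobolev estimates for two dimensional gravity water waves*, Astérisque 374 (2015).

[AD2] T. Alazard, J.-M. Delort, *Global solutions and asymptotic behavior for two dimensional gravity water waves*, Ann. Sci. Éc. Norm. Supér. 48 (2015).

[AIT] A. Ai, M. Ifrim, D. Tataru, *Two dimensional gravity waves at low regularity I: energy estimates*, arXiv:1910.05323.

[B] M. Berti, *Long time dynamics of space periodic water waves*, arXiv:2512.22115.

[BFP] M. Berti, R. Feola, F. Pusateri, *Birkhoff normal form and long time existence for periodic gravity water waves*, arXiv:1810.11549.

[BG] F. Bretherton, C. Garrett, *Wavetrains in inhomogeneous moving media*, Proc. Roy. Soc. A 302 (1968).

[CCFGL] A. Castro, D. Córdoba, C. Fefferman, F. Gancedo, M. López-Fernández, *Turning waves and breakdown for incompressible flows*, arXiv:1011.5996.

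[CM] R. Coifman, Y. Meyer, *Au delà des opérateurs pseudo-différentiels*, Astérisque 57 (1978).

[CMZ] D. Córdoba, L. Martínez-Zoroa, *Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\epsilon}\cap L^2$ force*, preprint (2023).

[CW] W. Craig, P. Worfolk, *An integrable normal form for water waves in infinite depth*, Physica D 84 (1995).

[DIP] Y. Deng, A. Ionescu, F. Pusateri, *On the wave turbulence theory of 2D gravity waves, I: deterministic energy estimates*, arXiv:2211.10826.

[DLZ] A. Dyachenko, Y. Lvov, V. Zakharov, *Five-wave interaction on the surface of deep fluid*, Physica D 87 (1995).

[DZ] A. Dyachenko, V. Zakharov, *Is free-surface hydrodynamics an integrable system?*, Phys. Lett. A 190 (1994).

[FG] R. Feola, F. Giuliani, *Quasi-periodic traveling waves on an infinitely deep perfect fluid under gravity*, Mem. Amer. Math. Soc. (2024).

[G] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).

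[HIT] J. Hunter, M. Ifrim, D. Tataru, *Two dimensional water waves in holomorphic coordinates*, Comm. Math. Phys. 346 (2016).

[IP] A. Ionescu, F. Pusateri, *Global solutions for the gravity water waves system in 2d*, Invent. Math. 199 (2015).

[IT] M. Ifrim, D. Tataru, *Two dimensional water waves in holomorphic coordinates II: global solutions*, Bull. Soc. Math. France 144 (2016).

[IV] V. Irisov, A. Voronovich, *Numerical simulation of wave breaking*, J. Phys. Oceanogr. 41 (2011).

[LMMT] B. Langella, A. Maspero, F. Murgante, S. Terracina, *Transfer of energy for pure-gravity water waves with constant vorticity*, arXiv:2604.08343.

[MM] A. Maspero, F. Murgante, *One dimensional energy cascades in a fractional quasilinear NLS*, preprint (2024).

[W1] S. Wu, *Well-posedness in Sobolev spaces of the full water wave problem in 2-D*, Invent. Math. 130 (1997).

[W2] S. Wu, *Almost global wellposedness of the 2-D full water wave problem*, Invent. Math. 177 (2009).

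[W3] S. Wu, *The quartic integrability and long time existence of steep water waves in 2D*, arXiv:2010.09117.
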